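\documentclass{amsproc}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem*{ward}{A Ward identity}
\newtheorem*{logsq}{The conductance of a contact}
\newtheorem*{dor}{Dorokhov's law in two dimensions}

\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cE}{\mathcal{E}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\artanh}{artanh}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{Symplectic networks and Dorokhov's law}
\author{Claude}
\date{Autonomous unpublished manuscript}

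\begin{abstract}
Random matrix theory predicts that the transmission eigenvalues of a metallic wire follow a bimodal law, found by Dorokhov, which reduces shot noise by a factor of one third. Nazarov (Phys.\ Rev.\ Lett.\ 73, 1994) argued that the same law governs metals of any shape and dimension. We prove this for edge contacts in a two-dimensional network of the symplectic class, with independent nodes of a particular distribution. The disorder is fixed, each link carries a single Kramers pair, and the convergence holds in probability. We also show that a contact of length $\ell$ has conductance of order exactly $(\log\ell)^2$. Both results follow from an exact integration by parts formula for the scattering matrix.
\end{abstract}

\maketitle

\section{Introduction}

A disordered metal transmits a few of its channels almost perfectly and blocks most of the others. The precise form of this statement is Dorokhov's law \cite{Dor}, which was obtained for thin, weakly disordered wires. Nazarov \cite{Naz} predicted that it does not depend on the geometry. In the plane, at fixed disorder and on large scales, the natural setting for this prediction is the symplectic class, the only Wigner--Dyson class expected to have a metallic phase there \cite{AALR,HLN}. We will prove it for a network model in this class, when the current is injected through a long contact on the edge of a deep sample. Along the way we determine the order of the conductance of such a contact.

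\subsection{Ward identities for symplectic networks}

We work with a network of the kind introduced by Obuse, Furusaki, Ryu and Mudry \cite{OFRM} for the quantum spin Hall effect. Every edge of the square lattice carries one wave in each direction. Every vertex scatters its four incoming waves by an antisymmetric unitary $4\times4$ matrix $S$, the antisymmetry expressing time reversal invariance. We take these matrices to be independent, with law
\begin{equation}\label{law}
\mu(dS)=\tfrac18\,(1-|S_{12}|^2)^{-3/2}(1-|S_{23}|^2)^{-3/2}\,\mu_0(dS).
\end{equation}
Here the legs of a vertex are numbered anticlockwise, and $\mu_0$ is the circular symplectic ensemble, that is, the probability measure invariant under $S\mapsto USU^T$ for unitary $U$. This choice has the following consequence (Theorem \ref{ward}).

\begin{ward}
Let $S$ be the scattering matrix of a rectangle, with its boundary legs numbered anticlockwise, and let $\pi u_k$ be the direction of leg $k$. Put $\sigma_{kl}=\sgn(l-k)$. For a vector $a$, let $\delta_a$ be the complex vector field given by $\delta_aS=R_a^T\sigma R_a$, where $R_a={\rm diag}(Sa)+{\rm diag}(a)S$. Then every smooth function $F$ of $S$ satisfies
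\[
\E[\delta_aF]=-\E\Big[F\sum_{k,l}(\sigma_{kl}-u_l+u_k)S_{kl}a_ka_l\Big].
\]
\end{ward}

The identity involves only the boundary, and its form does not depend on the size of the rectangle. It is a lattice relative of the non-local conservation laws of sigma models \cite{LP,Lus}. The factor $\sigma_{kl}-u_l+u_k$ measures the turning of a simple path between two legs, as in the parafermionic identities for loop models \cite{DCS,IWWZ}. The idea of choosing the disorder so that it retains an integrable structure is familiar from directed polymers \cite{Sep}. None of these results is needed in our proof.

\subsection{Large contacts}

A {\it contact} is a set $J$ of $\ell$ consecutive legs on one side of the rectangle. We connect $J$ to one reservoir and all other boundary legs to a second one. The {\it transmission eigenvalues} $T_1,\dots,T_\ell$ are the eigenvalues of $1-S_{JJ}S_{JJ}^\dagger$, and the {\it conductance} is $G=\sum_aT_a$.

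Write $G_0$ for the part of $G$ that is transmitted to the opposite side. We say that a sequence of contacts with $\ell\to\infty$ lies in {\it deep samples} if $G_0/(\log\ell)^2\to0$ in probability. This holds whenever the depth is large enough in terms of the width (Lemma \ref{deep}). The width, and the position of $J$ on its side, are arbitrary. Thus $J$ may be the whole end of a strip, may touch a corner, or may lie far from both corners. We have the following (Theorem \ref{cond}).

\begin{logsq}
In deep samples, $G/(\log\ell)^2$ is bounded away from $0$ and $\infty$ in probability.
\end{logsq}

This is the order suggested by weak antilocalisation \cite{HLN}. Informally, the conductivity at scale $r$ grows like $\log r$, and each end of the contact contributes $\int_1^\ell\log r\,dr/r$.

\subsection{Connections to random matrix theory}

In the random matrix theory of thin wires, the transmission eigenvalues evolve with the length according to the DMPK equation \cite{MPK,Bee}. In the metallic regime their density is $G/(2T\sqrt{1-T})$, from which Beenakker and B\"uttiker \cite{BB} deduced that the Fano factor $G^{-1}\sum_aT_a(1-T_a)$ equals $1/3$. Our main result (Theorem \ref{main}) recovers both statements.

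\begin{dor}
In deep samples, for every $x\in(0,1)$, we have in probability
\[
\frac{\#\{a:T_a\ge x\}}{G}\to\int_x^1\frac{dT}{2T\sqrt{1-T}},\qquad
\frac1G\sum_aT_a(1-T_a)\to\frac13 .
\]
\end{dor}

Diffusions of DMPK type have been derived rigorously from microscopic models by Bachmann and De Roeck \cite{BD}, Bachmann, Butz and De Roeck \cite{BBD}, and Valk\'o and Vir\'ag \cite{VV}. In these works the disorder tends to zero before the width grows. The derivations for general geometries, from \cite{Naz} to the recent \cite{GG}, rest on a diffusion approximation. We know of no proof in the literature for a two-dimensional model at fixed disorder. Our proof is specific to the law \eqref{law}, and it does not cover two reservoirs on opposite sides of a square.

\subsection{Organisation of the paper}

The first part of the paper is algebraic. Section \ref{model} describes the network, and Section \ref{wardsec} proves the Ward identity and computes two instances of it. The second part uses only these two instances. Section \ref{condsec} deals with the conductance and Section \ref{eigsec} with the transmission eigenvalues. A concentration lemma is placed in the appendix.

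\section{Scattering matrices and the network model}\label{model}

Let $\cM_m$ be the manifold of antisymmetric unitary $m\times m$ matrices. On it $\bar S=-S^{-1}=-S^\dagger$. We write $\|\cdot\|$ for the Hilbert--Schmidt norm and $D_a={\rm diag}(a)$. Real functions of the legs are identified with diagonal matrices. The letters $C,c$ denote positive absolute constants, as do the constants implicit in $O(\cdot)$.

\subsection{Nodes}

Under $\mu_0$, the vector $(|S_{12}|^2,|S_{13}|^2,|S_{14}|^2)$ is uniform on the simplex, while $|S_{23}|=|S_{14}|$ and $|S_{34}|=|S_{12}|$. An elementary integral then shows that $\mu$ is a probability measure. It is invariant under cyclic relabelling, and under $S\mapsto DSD$ for diagonal unitary $D$.

Put $\Delta_1=\det S_{\{1,2\},\{3,4\}}$ and $\Delta_2=\det S_{\{2,3\},\{4,1\}}$. Since $\bar S_{12}=S_{34}/\Pf S$ and $\bar S_{23}=S_{14}/\Pf S$,
\begin{equation}\label{minors}
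1-|S_{12}|^2=-\Delta_1/\Pf S,\qquad 1-|S_{23}|^2=\Delta_2/\Pf S .
\end{equation}
A node is {\it regular} if $\Delta_1\Delta_2\ne0$. This holds almost surely.

\subsection{Links}

Each leg has an incoming amplitude $a_k$ and an outgoing amplitude $b_k$, with $b=Sa$ at each node. To {\it link} two legs, say $1$ and $2$, is to impose
\[
\begin{pmatrix}b_1\\b_2\end{pmatrix}=z\Omega\begin{pmatrix}a_1\\a_2\end{pmatrix},\qquad
\Omega=\begin{pmatrix}0&1\\-1&0\end{pmatrix},\quad z=\pm1 .
\]
By the phase invariance of $\mu$, the choice of signs does not affect any distribution.

Consider a finite set of regular nodes in $\mathbb Z^2$, with any set of links between facing legs. The amplitudes entering through the free legs determine all the others. Indeed, if they vanish, then so do the outgoing amplitudes on free legs, by conservation of flux. Now take the nodes in lexicographic order. Each has two adjacent legs on which both amplitudes are already known to vanish, and regularity forces the rest to vanish.

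Such a network therefore has a unitary scattering matrix $S$. Suppose that $S$ is antisymmetric, put $s=S_{12}$, and link the legs ${\rm i}=\{1,2\}$. On the remaining legs ${\rm o}$, the new scattering matrix $S'$ is given by
\begin{equation}\label{glue}
a_{\rm i}=\Gamma S_{\rm io}a_{\rm o},\qquad S'=S_{\rm oo}+S_{\rm oi}\Gamma S_{\rm io},\qquad \Gamma=\frac{\Omega^{-1}}{z-s}.
\end{equation}
By induction, all our scattering matrices are antisymmetric. Moreover, $|S_{\rm io}a_{\rm o}|^2\le(1-|s|^2)|a_{\rm o}|^2$, and the phase of $s$ is uniform given $|s|$. Any link can be made last, so integrating the Poisson kernel gives, for every link,
\begin{equation}\label{intens}
\E|a_{\rm i}|^2\le|a_{\rm o}|^2 .
\end{equation}

From now on a {\it rectangle} has all its internal links made and all its boundary legs free.

\begin{lemma}\label{deep}
At fixed width, $G_0\to0$ in probability as the depth tends to infinity.
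\end{lemma}

\begin{proof}
Let the width be $w$, with the contact on top. Consider a $w\times w$ block in which each node joins north to east and south to west perfectly. It has no closed trajectories, and every wave entering at its top or bottom leaves sideways. By continuity, and since $\mu$ has full support, the following has positive probability for any $\epsilon\in(0,1)$: the scattering matrix of a random block, restricted to the top and bottom legs, has operator norm at most $\epsilon$.

With probability tending to one, the rectangle contains such a block. The parts above and below it conserve flux. So a unit wave entering at the top of the rectangle produces a wave of norm at most $(1-\epsilon^2)^{-1/2}$ entering the block. Hence $G_0\le w\epsilon^2/(1-\epsilon^2)$.
\end{proof}

\section{The Ward identity}\label{wardsec}

\subsection{Integration by parts}

Number the $m$ boundary legs of a rectangle anticlockwise. Let $u_k$ be constant along each side and increase by $1/2$ at each corner. Define
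\[
\sigma_{kl}=\sgn(l-k),\qquad W_{kl}=\sigma_{kl}-(u_l-u_k).
\]
Thus $W_{kl}$ is $\pm1$ for distinct legs on the same side, $\pm1/2$ for legs on adjacent sides, and $0$ for legs on opposite sides.

Each tangent space of $\cM_m$ is a real form of the space of complex antisymmetric matrices. A complex vector field $\delta$ on $\cM_m$ is therefore specified by an arbitrary antisymmetric matrix $\delta S$, and then $\delta\bar S=\bar S(\delta S)\bar S$. For $a\in\mathbb C^m$ and $b=Sa$, set
\[
\delta_aS=R_a^T\sigma R_a,\qquad R_a=D_b+D_aS .
\]
We will often use the relations
\begin{equation}\label{Rsym}
R_ax=R_xa,\qquad R_a^T{\bf 1}=0 .
\end{equation}
By the second one, $\delta_a$ is unchanged when leg $1$ is moved to the end of the list. So is $W$, because $u_1$ then increases by $2$. We may thus start the numbering anywhere.

Write $\delta_a=\sum_{i,j}a_ia_j\delta_{ij}$, where the vector fields $\delta_{ij}$ are symmetric in $i,j$. For a smooth function $M$ from $\cM_m$ to the complex symmetric matrices, put
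\[
V_M=\sum_{i,j}M_{ij}\delta_{ij},\qquad Z_M=\sum_{i,j}W_{ij}S_{ij}M_{ij}+\sum_{i,j}\delta_{ij}(M_{ij}).
\]

\begin{theorem}\label{ward}
For every rectangle and all smooth $F$ and $M$,
\[
\E[FZ_M]=-\E[V_MF].
\]
\end{theorem}

\begin{remark}
Expanding $\delta_aS=(D_b-SD_a)\sigma(D_b+D_aS)$ and replacing $aa^T$ by $M$ shows that
\begin{equation}\label{VM}
\|V_MS\|=\|V_M\bar S\|\le4\|M\|.
\end{equation}
\end{remark}

\begin{proof}[Proof of Theorem \ref{ward}]
Put $\gamma_k=a_kb_k$, so that $\sum_k\gamma_k=0$, and let $\tau=\sum_{k,l}\sigma_{kl}S_{kl}a_ka_l$. We write $\tau_A$ for the latter sum restricted to $k,l\in A$. Given the input $a$, let $a^\nu$ be the input at the node $\nu$. Let $\hat\delta_a$ be the vector field on regular configurations that acts on each node $\nu$ by $\delta_{a^\nu}$. We claim that
\begin{equation}\label{claim}
\hat\delta_aS=\delta_aS,\qquad
\dv\hat\delta_a=\tau+2\sum_ku_k\gamma_k=\sum_{k,l}W_{kl}S_{kl}a_ka_l,
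\end{equation}
where the divergence is taken with respect to the product of the measures $\mu$.

{\it Step 1. A single node.} The form $(\Pf S)^{-3}\bigwedge_{i<j}dS_{ij}$ is invariant under $S\mapsto USU^T$. By \eqref{minors}, $\mu$ is therefore locally a constant multiple of $(\Delta_1\Delta_2)^{-3/2}\bigwedge dS_{ij}$.

Write $R=R_a$. The derivative of its $j$-th column in the direction $e_ie_j^T-e_je_i^T$ is $a_i(e_i-e_j)$. Using $Ra=2\gamma$, the divergence with respect to $\bigwedge dS_{ij}$ is
\[
\sum_{i,j}a_i\big[(R^T\sigma)_{ii}-(R^T\sigma)_{ij}\big]=4\tau-2(3\gamma_1+\gamma_2-\gamma_3-3\gamma_4).
\]
Let $A=\{1,2\}$ and $B=\{3,4\}$. Since $R^T{\bf 1}=0$, the blocks $\sigma_{AB}$ and $\sigma_{BA}$ cancel in $R^T\sigma R$. Hence
\[
\delta_aS_{AB}=(R_{AA}^T\Omega D_a)S_{AB}-S_{AB}(D_a\Omega R_{BB}).
\]
Taking traces of the two bracketed factors, we find
\[
\delta_a\log\Delta_1=\tau_A+\tau_B=\tau-2(\gamma_1+\gamma_2).
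\]
Moving leg $1$ to the end replaces $\tau$ by $\tau-4\gamma_1$, so
\[
\delta_a\log\Delta_2=\tau-4\gamma_1-2(\gamma_2+\gamma_3).
\]
Altogether $\dv\delta_a=\tau+3\gamma_1+4\gamma_2+5\gamma_3+6\gamma_4$. This is \eqref{claim} with $u_k=k/2$.

{\it Step 2. Adding a link.} Suppose that \eqref{claim} holds for some network, with an ordering of its free legs and numbers $u_k$ such that $u_2=u_1-1$. We show that it still holds once legs $1$ and $2$ are linked.

Extend every input on ${\rm o}$ to ${\rm i}$ by \eqref{glue}. For extended vectors $a,x,y$, differentiating \eqref{glue} gives
\[
y_{\rm o}^T(\delta_aS')x_{\rm o}=y^T(\delta_aS)x=(R_ay)^T\sigma(R_ax).
\]
The link relation gives $(R_ax)_1+(R_ax)_2=0$, and likewise for $y$. So legs $1$ and $2$ drop out of the right-hand side. This proves the first half of \eqref{claim}.

The divergence acquires an extra term, because $a_{\rm i}$ now depends on $S$. Its variation is $\delta a=\Gamma(\delta S)a$, where $\Gamma$ is padded with zeros. By \eqref{Rsym}, the extra term is
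\[
\sum_ke_k^T\Gamma\big(R_{e_k}^T\sigma R_a+R_a^T\sigma R_{e_k}\big)a=\tr(\Gamma R_a^T\sigma R_a)=\frac{2\,\delta_as}{z-s}.
\]
Here we used $\sum_kR_{e_k}\Gamma^Te_k=0$, which holds because $\Gamma$ is antisymmetric. Splitting $\sigma$ into blocks as in Step 1, and using $b_1=za_2$ and $b_2=-za_1$, we get
\[
\delta_as=(s^2-z^2)a_1a_2+\sum_{k,l\in{\rm o}}\sigma_{kl}a_ka_lS_{k1}S_{l2}.
\]
By \eqref{glue}, the last sum equals $(z-s)(\tau'-\tau_{\rm o})/2$, where $\tau'$ is computed from $S'$. Also $\gamma_1=-\gamma_2=za_1a_2$ and $\tau=\tau_{\rm o}+2sa_1a_2$. The extra term is thus $\tau'-\tau-2\gamma_1$. Since $2(u_1\gamma_1+u_2\gamma_2)=2\gamma_1$, the new divergence is $\tau'+2\sum_{k\in{\rm o}}u_k\gamma_k$, as required.

{\it Step 3. The rectangle.} By \eqref{Rsym}, property \eqref{claim} passes to a disjoint union of two networks, with the lists of legs concatenated. Add the nodes row by row from the bottom, and from left to right in each row.

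A new node is first attached to its western neighbour if it has one, and otherwise to its southern neighbour. Make the relevant leg of that neighbour the last in the list, and let $u$ be its value. Append the legs of the new node anticlockwise, starting with the facing leg, with values $u-1$, $u-\frac12$, $u$, $u+\frac12$. This is allowed, as adding a constant to the values at one node does not affect \eqref{claim}. After a cyclic relabelling, Step 2 makes the link. If a second link is needed, its two legs are now consecutive, with values $u+\frac12$ and $u-\frac12$, and Step 2 applies again. At each stage $\pi u_k$ is the direction of leg $k$. This proves \eqref{claim}.

{\it Step 4. Integration.} Let $\chi$ be a smooth function of compact support, equal to $1$ near $0$. Let $\chi_K$ be the product over all nodes of
\[
\chi\big(K^{-1}\log(1-|S^\nu_{12}|^2)\big)\,\chi\big(K^{-1}\log(1-|S^\nu_{23}|^2)\big).
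\]
It has compact support among the regular configurations, so $\E\dv(\chi_KF\hat\delta_a)=0$. By \eqref{minors} and Step 1, $|\hat\delta_a\chi_K|\le CK^{-1}\sum_\nu|a^\nu|^2$. By \eqref{intens}, this tends to zero in mean as $K\to\infty$. We conclude that
\[
\E\Big[\delta_aF+F\sum_{k,l}W_{kl}S_{kl}a_ka_l\Big]=0 .
\]
Extract the coefficient of $a_ia_j$, replace $F$ by $FM_{ij}$, and sum over $i,j$.
\end{proof}

\subsection{Two choices of test matrix}

Let $c_{ij}=|S_{ij}|^2$, which is symmetric with unit row sums. For real functions $f$ of the legs, define
\[
(Lf)_i=\sum_jc_{ij}(f_i-f_j),\qquad
h_f(k)=-\tfrac12(\sigma Lf)_k=\sum_{l<k}(Lf)_l+\tfrac12(Lf)_k .
\]
A cyclic relabelling changes $h_f$ by an additive constant.

\begin{proposition}\label{tests}
{\rm(i)} If $f,g$ are real and $M_{ij}=\bar S_{ij}(f_i-f_j)(g_i+g_j)$, then $\re Z_M$ equals
\[
Z(f,g):=\sum_{i,j}W_{ij}c_{ij}(f_i-f_j)(g_i+g_j)-2\langle h_f,Lg\rangle .
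\]
{\rm(ii)} Let $t$ be real with $|t_k|\le1/2$, and put
\[
\xi=\artanh t,\quad N=(S-tSt)^{-1},\quad P=StN,\quad Y=S+StNtS .
\]
If $M=[N,t]+[\bar S,\xi]$, then $\re Z_M$ is the real part of
\begin{align*}
\mathcal Z(t):={}&\sum_{k,l}\sigma_{kl}(t_l-t_k)(1-t_kt_l)(P_{kl}P_{lk}+N_{kl}Y_{kl})\\
&-\sum_{k,l}(u_l-u_k)(t_l-t_k)S_{kl}N_{kl}+\sum_{k,l}W_{kl}c_{kl}(\xi_l-\xi_k).
\end{align*}
\end{proposition}

\begin{proof}
Write $\{A,B\}=\sum_{k,l}\sigma_{kl}A_{kl}B_{kl}$, which vanishes if $A$ or $B$ is diagonal. Polarisation gives
\[
2y^T(\delta_{ij}S)x=(R_{e_i}y)^T\sigma R_{e_j}x+(R_{e_j}y)^T\sigma R_{e_i}x .
\]
Take $y=U^Te_i$ and $x=Ve_j$, and sum over $i,j$. The two terms give, in order,
\begin{equation}\label{contr}
2\sum_{i,j}\big(U(\delta_{ij}S)V\big)_{ij}=p(U)^T\sigma\,p(V)+Q(U,V),
\end{equation}
where $p(U)_k=\sum_iS_{ki}(U_{ki}+U_{ik})$ and
\[
Q(U,V)=\{SU,VS\}+\{US,SV\}+\{U,SVS\}+\{SUS,V\}.
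\]

(i) The variation of $f\bar Sg$ is $U(\delta S)V$, with $U=f\bar S$ and $V=\bar Sg$. Here $p(U)=Lf$ and $p(V)=-Lg$. The second term of $Q$ vanishes and the last two cancel. The first is $\{SfS^\dagger,\overline{SgS^\dagger}\}$, which is imaginary because both matrices are Hermitian. So $f\bar Sg$ contributes $-\frac12\langle Lf,\sigma Lg\rangle$ to the real part of $\sum\delta_{ij}(M_{ij})$. It remains to use $M=fg\bar S-\bar Sfg+f\bar Sg-g\bar Sf$ and $L{\bf 1}=0$.

(ii) The term $[\bar S,\xi]$ is covered by (i), with $g$ constant. For the other term, $[N,t]=Nt+(Nt)^T$ and
\[
\delta(Nt)=Nt(\delta S)tNt-N(\delta S)Nt .
\]
The matrices $N$ and $tNt$ are antisymmetric, so $p$ vanishes on them. By \eqref{contr}, the derivative part of $Z_{[N,t]}$ is therefore $Q(Nt,tNt)-Q(N,Nt)$. The definition of $N$ gives
\begin{gather*}
SN=1+tP,\qquad NS=1+P^Tt,\qquad NtS=P^T,\\
SNtS=tY,\qquad SNS=S+tYt .
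\end{gather*}
Consequently
\begin{align*}
Q(Nt,tNt)&=\{tPt,tP^T\}+\{P^T,Pt\}+\{Nt,Y-S\}+\{tY,tNt\},\\
Q(N,Nt)&=\{tP,P^T\}+\{P^Tt,tPt\}+\{N,tY\}+\{S+tYt,Nt\}.
\end{align*}
The difference is the first sum in $\mathcal Z(t)$, minus $2\{S,Nt\}$. This last term cancels the contribution of $\sigma$ to $\sum_{k,l}W_{kl}S_{kl}N_{kl}(t_l-t_k)$.
\end{proof}

\section{The conductance of a contact}\label{condsec}

Fix a contact $J$ with $\ell\ge3$ legs, and put $n=\log\ell$. Write
\[
c(A,B)=\sum_{i\in A,\,j\in B}c_{ij},\qquad G(I)=c(I,I^c).
\]
Then $G=G(J)$, and $G_0=c(J,B)$ with $B$ the opposite side.

\begin{theorem}\label{cond}
For every rectangle, every contact and all $\epsilon,K>0$,
\[
\PP(1+G\le\epsilon n^2)\le C\epsilon^{1/12},\qquad \PP(G\ge Kn^2,\ G_0\le G/2)\le C/K .
\]
\end{theorem}

The proof occupies the rest of this section. Derivatives will be estimated by the following consequence of \eqref{VM} and the Cauchy--Schwarz inequality, valid for any fixed array $d$:
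\begin{equation}\label{grad}
\Big|V_M\sum_{i,j}c_{ij}d_{ij}\Big|\le8\|M\|\Big(\sum_{i,j}c_{ij}|d_{ij}|^2\Big)^{1/2}.
\end{equation}

\subsection{Comparison of intervals}

For an initial segment $A$ of $J$, let
\[
\Phi(A)=\tfrac14Z(1_A,{\bf 1})=\sum_{i\in A,\,j\notin A}W_{ij}c_{ij}.
\]
The corresponding test matrix satisfies $\|M\|^2\le CG(A)$. By \eqref{grad}, Lemma \ref{conc}(i) applies with $H=G(A)$. So there are random variables $X_A\ge0$ such that
\[
|\Phi(A)|\le G(A)/100+X_A,\qquad \PP(X_A>x)\le2e^{-cx}.
\]
Their maximum $X$ satisfies $\E X^2\le Cn^2$.

We have $W_{ij}=1$ for $i\in A$ and $j\in J\setminus A$, so $c(A,J\setminus A)\le|\Phi(A)|+G$. Also $G(A)\le G+c(A,J\setminus A)$. It follows that $c(A,J\setminus A)\le2(G+X_A)$. Every interval $I\subset J$ is a difference $A'\setminus A$ of initial segments, and we obtain
\begin{equation}\label{comp}
|\Phi(A)|\le G/30+2X,\qquad G(I)\le5G+2X_A+2X_{A'} .
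\end{equation}
In particular, $G_*:=\max_IG(I)\le5(G+X)$, the maximum being over intervals in $J$.

\subsection{Crossings}

Write $h_I$ for $h_{1_I}$, and define
\[
\beta=\max_{I,A}|\langle h_I,L1_A\rangle|,\qquad
\cE(f)=\sum_{\substack{i<j\\ i\text{ or }j\in J}}c_{ij}(f_i-f_j)^2,
\]
where $I$ and $A$ range over intervals in $J$. If we picture $c_{ij}$ as the weight of a chord, then $\beta$ bounds a weighted number of crossings of chords. The next lemma, which is deterministic, makes this precise.

\begin{lemma}\label{cross}
Let $I\subset J$ be an interval.

{\rm(i)} If the boundary is divided into consecutive arcs $I',I'',B',B''$ with $I=I'\cup I''$, then $c(I',B')\,c(I'',B'')\le\beta$.

{\rm(ii)} $\cE(h_I)\le C(1+\beta)\,G(I)$.
\end{lemma}

\begin{proof}
Relabel so that $I=\{1,\dots,k\}$. Put $h=h_I$, $D=G(I)$ and $w_i=|(L1_I)_i|\le1$. Then
\[
h_i=\sum_{l<i}w_l+\tfrac12w_i\quad(i\le k),\qquad h_j=\sum_{l>j}w_l+\tfrac12w_j\quad(j>k).
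\]
So $h$ takes values in $[0,D]$, increases on $I$ and decreases on $I^c$.

Let $A_z=\{1,\dots,z\}$. Call $z<m$ {\it admissible} if $z$ or $z+1$ lies in $J$. In that case $A_z$ or its complement is an interval in $J$, and so $|\langle h,L1_{A_z}\rangle|\le\beta$. For $z\le k$,
\begin{equation}\label{cut}
-\langle h,L1_{A_z}\rangle=\sum_{i\le z<j\le k}c_{ij}(h_j-h_i)+\sum_{i\le z,\ j>k}c_{ij}(h_j-h_i).
\end{equation}
For $j>k$, put $v_j=c(A_z,\{j\})$ and $v'_j=w_j-v_j=c(I\setminus A_z,\{j\})$. Since $\sum_{i\le z}w_ih_i=\frac12(\sum_jv_j)^2$, the second sum in \eqref{cut} equals
\[
\sum_{j>k}v_j\Big(\sum_{l>j}v'_l+\tfrac12v'_j\Big).
\]
The first sum is non-negative, and (i) follows.

Now multiply \eqref{cut} by $h_{z+1}-h_z$ and sum over $z<k$. We have $\sum w_ih_i=D^2/2$ over each of $I$ and $I^c$, so this gives
\[
D\beta\ge\sum_{i<j\le k}c_{ij}(h_i-h_j)^2+\sum_{i\le k<j}c_{ij}(h_i-h_j)h_i .
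\]
Likewise $\sum w_ih_i^2=D^3/3-\sum w_i^3/12$ over each of $I$ and $I^c$. Hence the last sum is at least $\frac12\sum_{i\le k<j}c_{ij}(h_i-h_j)^2-D/24$. This deals with the pairs that meet $I$.

For admissible $z>k$, the argument for \eqref{cut}, with the roles of $I$ and $I^c$ exchanged, gives
\[
\sum_{k<i\le z<j}c_{ij}(h_i-h_j)\le\beta .
\]
Multiply by $h_z-h_{z+1}$ and sum over these $z$. This bounds by $D\beta$ the contribution of the pairs in $I^c$ that span only admissible $z$. Any other pair in $I^c$ that meets $J$ spans one of the two ends of $J$. These ends are admissible, so such pairs contribute at most $2D\beta$.
\end{proof}

\begin{lemma}\label{beta}
For $g\ge n$, we have $\E[1+\beta;\,G\le g]\le C\big(g+(ng)^{2/3}\big)$.
\end{lemma}

\begin{proof}
Consider the family $Z(1_I,1_A)$, with $I,A$ intervals in $J$. It has at most $\ell^4$ members, and its test matrices satisfy $\|M\|^2\le CG_*$. By the definition of $Z$,
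\[
\beta\le\tfrac12\max_{I,A}|Z(1_I,1_A)|+2G_* .
\]
The variation of $\langle h_I,L1_A\rangle$ is $\langle h_I,(\delta L)1_A\rangle-\langle h_A,(\delta L)1_I\rangle$. By \eqref{grad} and Lemma \ref{cross}(ii), the derivative of any member of the family along any of its vector fields is therefore at most $\Theta=CG_*\sqrt{1+\beta}$.

Let $F$ be a smooth function of $G/g$ with values in $[0,1]$, equal to $1$ for $G\le g$ and to $0$ for $G\ge2g$. Its derivatives along these fields are at most $\Theta'=C\sqrt{G_*/g}\,1_{\{G\le2g\}}$. Put $b=\E[F(1+\beta)]$. Since $\E[G_*^2;\,G\le2g]\le Cg^2$, we have $\E\Theta'\le C$ and $\E[F\Theta]\le Cg\sqrt b$. Lemma \ref{conc}(ii) now gives
\[
b\le Cg+C(ng\sqrt b)^{1/2},
\]
which implies the claim.
\end{proof}

\subsection{The upper bound}

We use bisection to find a point of $J$ that is spanned by few chords. Say that a leg is to the {\it right} of an interval $I\subset J$ if it follows $I$ on the same side or lies on the next side. Define {\it left} symmetrically. We allow $I$ to be empty, in which case it is a {\it cut}, located between two legs of $J$ or at an end of $J$. Let $U(I)$ be the sum of $c_{ij}$ over $i$ to the left and $j$ to the right of $I$, with $i$ or $j$ in $J$. Thus $U(J)=0$.

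Suppose $I$ is non-empty. Let $a(z)$ be the weight of the chords from $\{i\in I:i\le z\}$ to the right of $I$. Let $b(z)$ be the weight of those from $\{i\in I:i>z\}$ to the left of $I$. By Lemma \ref{cross}(i), $a(z)b(z)\le\beta$. If $z$ is the first leg of $I$ with $a(z)\ge b(z)$, then $b(z)\le\sqrt\beta$ and $a(z-1)\le\sqrt\beta$.

Removing $z$ therefore leaves two intervals, for each of which $U$ is at most $U(I)+\sqrt\beta+1$. Keep the shorter one and repeat. After at most $1+\log_2\ell$ steps we reach a cut with $U\le Cn(1+\sqrt\beta)$.

For a cut, let $U'\le U$ be the same sum with the weights $|W_{ij}|c_{ij}$. The value of $U'$ at the end of an initial segment $A$, minus its value at the start of $J$, is $\Phi(A)$. Also, the values of $U'$ at the two ends of $J$ add up to at least $(G-G_0)/2$. Hence, by \eqref{comp},
\[
G-G_0\le Cn(1+\sqrt\beta)+6(G/30+2X).
\]
We may assume that $K$ is large. Let $g\ge Kn^2$. If $g/2<G\le g$ and $G_0\le G/2$, then $\beta\ge cg^2/n^2$ or $X\ge cg$. By Lemma \ref{beta} and Markov's inequality, this has probability at most $Cn^2/g$. Summing over dyadic $g$ proves the second inequality of Theorem \ref{cond}.

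\subsection{The lower bound}

Let $p_\ell(\epsilon)$ be the supremum of $\PP(1+G\le\epsilon\log^2\ell)$ over all rectangles and all contacts with $\ell$ legs. It vanishes for $\epsilon<n^{-2}$. Assume that $n^{-2}\le\epsilon\le1$ and that $\ell$ is large. We will compare $J$ with much shorter contacts.

Put $\rho=\lfloor\ell^{1/10}\rfloor$ and $\rho'=\lfloor\sqrt\rho\rfloor$, and identify $J$ with $\{1,\dots,\ell\}$. Let $\Av$ denote the average over the $k=\ell-2\rho+1$ integers $x\in[\rho,\ell-\rho]$. Set $I_x=(x-\rho,x]$. Define the logarithmic profile
\[
g_x(i)=\Big(1-\frac{\log\max(x+1-i,\,i-x)}{\log\rho}\Big)_+,\qquad i\in J,
\]
and let $g_x=0$ outside $J$. For $i\in J$, let $d_{ij}$ be the distance from $i$ to $j$ if $j$ lies on the same side, and $\infty$ otherwise. For integers $1\le s\le\rho$, put
\[
\Lambda(s)=\frac1k\sum_{i\in J}\sum_jc_{ij}\min(d_{ij},s)\ge1 .
\]
Counting translates gives
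\begin{equation}\label{avG}
0\le\Lambda(s)-\Av G((x-s,x])\le C\rho^2/\ell .
\end{equation}
The error here, and in \eqref{first} below, comes from the legs within $2\rho$ of an end of $J$.

Let $\bar Z=\Av Z(1_{I_x},g_x)$. Its test matrix has entries at most $4\rho|S_{ij}|/k$, supported on pairs that meet $J$. So it has norm at most $C\rho\ell^{-1/2}$. Each $Z(1_{I_x},g_x)$ has derivatives bounded as in \eqref{grad}, with an array of size $O(\rho)$ supported on pairs that meet $(x-\rho,x+\rho]$. Taking $F=\bar Z$ in Theorem \ref{ward}, we get
\begin{equation}\label{barZ}
\E\bar Z^2\le C\rho^{5/2}\ell^{-1/2}\le C\ell^{-1/4}.
\end{equation}

Consider the first term of $\bar Z$. A pair $i<j$ on the side of $J$ is separated by the right end of $I_x$, with $g_x(i)\ge1/2$, for at least $\min(d_{ij},\rho')$ values of $x$. Negative terms have $i\in I_x$ and $j$ to the left of $I_x$, so that $g_x(j)=0$. For a given pair, the sum of $g_x(i)$ over these $x$ is at most $\min(d_{ij},\rho)/\log\rho$, by monotonicity of the profile. Finally, pairs with $d_{ij}\ge\rho$ contribute at most $\Lambda(\rho)\rho'/\rho$ to $\Lambda(\rho')$. Therefore
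\begin{equation}\label{first}
2\Av\sum_{i\in I_x,\,j\notin I_x}W_{ij}c_{ij}\big(g_x(i)+g_x(j)\big)\ge\tfrac12\Lambda(\rho')-\frac{C\Lambda(\rho)}n-\frac{C\rho^2}\ell .
\end{equation}

For the second term, note that $\sum_{s\ge1}\log^2(1+d/s)\le Cd$ and $\sum_{s\le\rho}\log^2(\rho/s)\le C\rho$. These give $\Av\cE(g_x)\le C\Lambda(\rho)/n^2$. By the Cauchy--Schwarz inequality, Lemma \ref{cross}(ii) and \eqref{avG},
\[
\Av|\langle h_{I_x},Lg_x\rangle|\le C\Lambda(\rho)\sqrt{1+\beta}/n .
\]
We conclude that
\begin{equation}\label{growth}
\Lambda(\rho')\le C\Lambda(\rho)\sqrt{1+\beta}/n\qquad\text{whenever }|\bar Z|\le1/8 .
\end{equation}

Let $\mathcal A$ be the event $1+G\le\epsilon n^2$. By \eqref{comp} and \eqref{avG}, $\E[\Lambda(\rho)^2;\mathcal A]\le C(\epsilon n^2)^2$. Lemma \ref{beta}, with $g=\max(n,\epsilon n^2)$, gives $\E[1+\beta;\mathcal A]\le C\epsilon^{1/3}n^2$. So the right-hand side of \eqref{growth}, restricted to $\mathcal A$, has mean at most $C\epsilon^{7/6}n^2$. Using \eqref{barZ}, we find
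\[
\PP\big(\mathcal A,\ \Lambda(\rho')\ge\epsilon^{13/12}n^2\big)\le C\epsilon^{1/12}+C\ell^{-1/4}\le C\epsilon^{1/12}.
\]
If instead $\Lambda(\rho')<\epsilon^{13/12}n^2$, then at least half of the contacts $I=(x-\rho',x]$ have $1+G(I)\le4\epsilon^{13/12}n^2$. Since $n\le C\log\rho'$, we have shown that, for all large $\ell$ and all $\epsilon\le1$,
\[
p_\ell(\epsilon)\le2p_{\rho'}(C_1\epsilon^{13/12})+C_1\epsilon^{1/12}.
\]
Choose $\epsilon_0\le1$ so small that $2(C_1\epsilon_0^{1/12})^{1/12}\le1/2$, and that $p_\ell(\epsilon_0)=0$ for the finitely many remaining $\ell$. Induction on $\ell$ then gives $p_\ell(\epsilon)\le\max(2C_1,\epsilon_0^{-1/12})\,\epsilon^{1/12}$ for all $\epsilon$. This completes the proof of Theorem \ref{cond}. \qed

\section{Transmission eigenvalues}\label{eigsec}

\subsection{The bimodal law}

We now turn to the second test matrix of Proposition \ref{tests}.

\begin{theorem}\label{main}
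Consider a sequence of contacts in deep samples. For every continuous function $f$ on $[0,1]$,
\[
\frac1G\sum_{a=1}^\ell T_af(T_a)\longrightarrow\int_0^1\frac{f(T)}{2\sqrt{1-T}}\,dT\qquad\text{in probability.}
\]
\end{theorem}

\begin{remark}
The choice $f(T)=1-T$ gives the Fano factor $1/3$. Approximating $T^{-1}1_{\{T\ge x\}}$ by continuous functions gives the other statement in the introduction.
\end{remark}

Number the legs so that $J$ comes first, with $u=0$ on $J$. For $k\in J$ and $l\notin J$, we then have $W_{kl}=W_l:=1-u_l$. This takes the values $1,\frac12,0,-\frac12,-1$ on five consecutive arcs, of which the first and last may be empty. Put $r=S_{JJ}$ and $q=S_{JJ^c}$. Fix $\theta\in(0,\frac12]$, and define
\[
\omega_l=\theta\big(q^\dagger(1-\theta^2rr^\dagger)^{-1}q\big)_{ll}-(q^\dagger q)_{ll}\artanh\theta,\qquad l\notin J .
\]
Since $qq^\dagger=1-rr^\dagger$,
\begin{equation}\label{omega}
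\sum_{l\notin J}\omega_l=\sum_a\frac{\theta T_a}{1-\theta^2(1-T_a)}-G\artanh\theta .
\end{equation}
We will take a function $t$ that rises slowly from $0$ to $\theta$ along $J$ and then drops to zero. The next lemma says that only the drop contributes to $\mathcal Z(t)$.

\begin{lemma}\label{slow}
Let $s:J\to[0,1]$, $B\subset J^c$ and $\epsilon\in(0,1]$ satisfy
\begin{equation}\label{hyp}
\|sr-rs\|^2+\|sq-q1_B\|^2\le\epsilon^2G .
\end{equation}
Let $t=\theta s$ on $J$ and $t=0$ elsewhere. Then $\|[t,S]\|^2\le CG$, and
\[
\mathcal Z(t)=2\sum_{l\in B}W_l\,\omega_l+O(\epsilon G).
\]
\end{lemma}

\begin{proof}
The first claim follows from \eqref{hyp} and $\|q\|^2=G$. Put $\Delta=1-trtr^\dagger$, a matrix indexed by $J$. From $N=S^\dagger(1-tStS^\dagger)^{-1}$ we get
\[
N_{JJ}=r^\dagger\Delta^{-1},\qquad N_{J^cJ}=q^\dagger\Delta^{-1}.
\]
So the $JJ$ blocks of $N$, $P$ and $Y$ are geometrically convergent series of words in $t,r,r^\dagger$. The $JJ^c$ blocks of $N$, $P$, $P^T$ and $Y$ are such series multiplied on the right by $q$ or $\bar q$. By \eqref{hyp}, moving $s$ past $r$ or $r^\dagger$ costs at most $\epsilon\sqrt G$ in norm. The same holds for moving $s$ past $q$ or $\bar q$, after which it becomes $1_B$. The number of moves needed in a word is at most quadratic in its length, so these errors are summable.

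{\it Pairs inside $J$.} Put $\kappa=(1-t^2)^{-1}$. Since $S-tSt=(1-t^2)S+t[t,S]$,
\[
\|N+\bar S\kappa\|+\|P-t\kappa\|+\|Y-\kappa S\|\le C\sqrt G .
\]
The commutators of $t$ with the $JJ$ blocks of $P$, $Y$ and $\bar S$ have norm $O(\epsilon\sqrt G)$. We absorb the factor $t_l-t_k$ into such a commutator and apply the Cauchy--Schwarz inequality. At a total cost $O(\epsilon G)$, this replaces $P_{kl}P_{lk}$ by $0$ and $N_{kl}Y_{kl}$ by $-c_{kl}\kappa_k\kappa_l$. Now
\[
(t_l-t_k)(1-t_kt_l)\kappa_k\kappa_l=\tfrac12\sinh\big(2(\xi_l-\xi_k)\big)=\xi_l-\xi_k+O\big((s_l-s_k)^2\big).
\]
On these pairs $u_k=u_l$ and $W_{kl}=\sigma_{kl}$. Hence they contribute $O(\epsilon G)$ to $\mathcal Z(t)$.

{\it Pairs with one leg in $J$.} These contribute
\[
-2\sum_{k\in J,\,l\notin J}\Big[t_k\big(P_{kl}P_{lk}+N_{kl}Y_{kl}-u_lS_{kl}N_{kl}\big)+W_lc_{kl}\xi_k\Big].
\]
Each term pairs two $J\times J^c$ matrices of norm $O(\sqrt G)$. Expand them, and $\xi$, in powers of $t$, and move every $s$ to the far right. As $1_B$ is a projection, this restricts the sum to $l\in B$ and replaces $t$ by $\theta1_J$, at a cost $O(\epsilon G)$. For $t=\theta1_J$ we have $\Delta=1-\theta^2rr^\dagger$ and
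\[
Y_{JJ^c}=\Delta^{-1}q,\qquad (P_{JJ^c})^T=\theta q^\dagger\Delta^{-1}r,\qquad (P_{J^cJ})^T=\theta r^\dagger\Delta^{-1}q .
\]
Therefore, for $l\notin J$,
\[
\sum_{k\in J}(P_{kl}P_{lk}+N_{kl}Y_{kl})=\big(q^\dagger\Delta^{-1}(\theta^2rr^\dagger-1)\Delta^{-1}q\big)_{ll}=-(q^\dagger\Delta^{-1}q)_{ll}.
\]
The sum $\sum_{k\in J}S_{kl}N_{kl}$ has the same value. This gives $2\sum_{l\in B}W_l\omega_l$. Pairs outside $J$ contribute nothing.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Theorem \ref{cond}, Lemma \ref{beta} and \eqref{comp}, with probability tending to one,
\begin{equation}\label{good}
n^{1.9}\le G\le n^{2.1},\qquad\beta\le n^{2.2},\qquad G_*\le CG .
\end{equation}
On this event, Lemma \ref{cross}(ii) shows that $h=h_J$ satisfies $\cE(h)\le Cn^{0.3}G^2$. Put $\epsilon=n^{-0.2}$ and $k=\lceil\epsilon^{-2}\rceil$.

The function $s$ will depend on the sample, so we first control all candidates at once. There are at most $(\ell+1)^k$ non-decreasing functions $s:J\to\{0,\frac1k,\dots,1\}$. For each of them, let $t=\theta s1_J$ and $H=\|[t,S]\|^2$. Each matrix $A$ among $S,\bar S,N,P,P^T,Y$ satisfies
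\[
\|[t,A]\|\le C\sqrt H,\qquad \|\delta A\|\le C\|\delta S\|.
\]
Every term of $\mathcal Z(t)$ is a product of entries of two such matrices, an increment of $t$ and a bounded deterministic factor. Hence $\|M\|\le C\sqrt H$, and by \eqref{VM} both $|V_M\re\mathcal Z(t)|$ and $|V_MH|$ are at most $CH$. We apply Lemma \ref{conc}(i) with $x=2kn$. With probability tending to one, all these $s$ satisfy
\begin{equation}\label{allt}
|\re\mathcal Z(t)|\le\epsilon H+Ckn/\epsilon\le\epsilon H+Cn^{1.6}.
\end{equation}

Now let $B$ be an initial segment of $J^c$, and put $y=G-c(J,B)$. Then $h\ge y$ on $B$, and $h\le y$ on the rest of $J^c$. Let $\psi$ equal $0$ below $y-\epsilon^2G$ and $1$ above $y+\epsilon^2G$, and be linear in between. For $i\in J$, let $s_i$ be $\psi(h_i)$ rounded down to a multiple of $1/k$. This function is non-decreasing. It has at most $k$ jumps, and the chords inside $J$ that span a given jump have weight at most $G_*$. So on the event \eqref{good},
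\[
\|sr-rs\|^2\le\frac{C\cE(h)}{\epsilon^4G^2}+\frac{CG_*}k\le C\epsilon^2G .
\]
Next, suppose that $i\in J$, $l\notin J$ and $s_i\ne1_B(l)$. Then $|h_i-y|\le\epsilon^2G$ or $|h_i-h_l|\ge\epsilon^2G$. By the formula for $h$, the pairs of the first kind have total weight at most $2\epsilon^2G+1$. Hence
\[
\|sq-q1_B\|^2\le2\epsilon^2G+1+\frac{\cE(h)}{\epsilon^4G^2}\le C\epsilon^2G .
\]
Lemma \ref{slow}, with $C\epsilon$ in place of $\epsilon$, and \eqref{allt} now give $\sum_{l\in B}W_l\omega_l=O(\epsilon G)$.

Taking differences, the sum of $\omega_l$ over each of the four arcs with $W_l\ne0$ is $O(\epsilon G)$. The fifth arc is the opposite side, and it contributes $O(G_0)$. Since $G_0/G\to0$ in probability, \eqref{omega} yields
\[
\frac1G\sum_a\frac{\theta T_a}{1-\theta^2(1-T_a)}\longrightarrow\artanh\theta=\int_0^1\frac{\theta}{1-\theta^2(1-T)}\,\frac{dT}{2\sqrt{1-T}}
\]
in probability. The functions $(1-\theta^2(1-T))^{-1}$, $0<\theta\le\frac12$, span a dense subspace of $C[0,1]$, and the theorem follows.
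\end{proof}

\subsection{A note on entanglement}

A network of scatterers can also be read as a tensor network of free fermions, or as a non-unitary circuit \cite{JBKL}. Its boundary state has two orbitals per leg, and is the Slater determinant that fills the graph of $S$. The correlation matrix of this state, restricted to $J$, has eigenvalues $(1\pm\sqrt{1-T_a})/2$. The R\'enyi entropy of $J$ is therefore
\[
\mathcal S_\alpha=2\sum_aH_\alpha\Big(\frac{1+\sqrt{1-T_a}}2\Big),\qquad
H_\alpha(\lambda)=\frac{\log(\lambda^\alpha+(1-\lambda)^\alpha)}{1-\alpha}.
\]

\begin{cor}
In deep samples, for every $\alpha>1$,
\[
\mathcal S_\alpha/G\longrightarrow\frac{\pi^2}{12}\Big(1+\frac1\alpha\Big)\qquad\text{in probability.}
\]
In particular, $\mathcal S_\alpha$ is of order $(\log\ell)^2$.
\end{cor}

\begin{remark}
The same order of growth and the same dependence on $\alpha$ were predicted by Fava, Piroli, Swann, Bernard and Nahum \cite{FPSBN} for monitored Majorana chains. Those chains belong to a different symmetry class, and are not covered here.
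\end{remark}

\begin{proof}
For $\alpha>1$, the function $T^{-1}H_\alpha((1+\sqrt{1-T})/2)$ extends continuously to $[0,1]$. Apply Theorem \ref{main} and the standard integral
\[
\int_0^1\frac{H_\alpha(\lambda)}{\lambda(1-\lambda)}\,d\lambda=\frac{\pi^2}6\Big(1+\frac1\alpha\Big).\qedhere
\]
\end{proof}

\section{Conclusions}

For one distribution of the nodes, the scattering matrix of a planar symplectic network satisfies an exact integration by parts formula. One instance of this formula relates the conductance to crossings of chords, and fixes its order at $(\log\ell)^2$. A second instance forces the transmission eigenvalues to follow Dorokhov's law. Neither argument requires a small parameter or a proof of diffusion.

We have not shown that $G/(\log\ell)^2$ converges. Transmission between opposite sides, where $W$ vanishes, also remains to be understood, as does the stability of the results under a change of the node distribution.

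\appendix

\section{}

The following lemma turns integration by parts into concentration. Part (i) is a variant of the argument of Chatterjee \cite{Cha}, and part (ii) uses the usual smooth approximation of a maximum. Call $(V,Z)$ a {\it pair} if $V$ is a complex vector field on $\cM_m$, $Z$ is a smooth real function, and $\E[FZ]=-\re\E[VF]$ for all smooth real $F$. By Theorem \ref{ward}, $(V_M,\re Z_M)$ is a pair.

\begin{lemma}\label{conc}
{\rm(i)} Let $(V,Z)$ be a pair, and let $H\ge0$ be smooth, with $|VZ|\le C_0H$ and $|VH|\le C_0H$. Then, for $0<\epsilon\le1$ and $x>0$,
\[
\PP(|Z|\ge\epsilon H+2C_0x/\epsilon)\le2e^{-x}.
\]

{\rm(ii)} Let $(V_i,Z_i)$, $1\le i\le k$, be pairs, and let $0\le F\le1$ be smooth. If $|V_iZ_j|\le\Theta$ and $|V_iF|\le\Theta'$ for all $i,j$, then
\[
\E\big[F\max_i|Z_i|\big]\le\big(8\log(2k)\,\E[F\Theta]\big)^{1/2}+\E\Theta' .
\]
\end{lemma}

\begin{proof}
(i) Let $y=\epsilon(Z-\epsilon H)/(2C_0)$. Then $|Vy|\le\epsilon H$, so $\E[e^yZ]\le\epsilon\,\E[e^yH]$. In other words, $\E[ye^y]\le0$. Since $e^y\le1+ye^y$, it follows that $\E e^y\le1$. Apply Markov's inequality, and repeat with $(-V,-Z)$.

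(ii) Add the pairs $(-V_i,-Z_i)$ to the family. For $\lambda>0$, put $w_i=e^{\lambda Z_i}/\sum_je^{\lambda Z_j}$. Then
\[
\max_iZ_i\le\sum_iw_iZ_i+\lambda^{-1}\log(2k),\qquad |V_iw_i|\le2\lambda\Theta w_i .
\]
Integrating by parts gives $\sum_i\E[Fw_iZ_i]\le2\lambda\E[F\Theta]+\E\Theta'$. It remains to optimise over $\lambda$.
\end{proof}

\end{document}
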